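# Current fluctuations in a boundary-driven lattice gas: the Bodineau–Derrida formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute every cumulant of the current through a one-dimensional gradient speed-change exclusion process between two reservoirs of arbitrary densities. Time is sent to infinity before the length of the system. The cumulants are those predicted by the additivity principle of Bodineau and Derrida, with an error one order smaller in the length. We do not assume exact solvability, monotonicity or proximity to equilibrium.

## 1. Introduction

This paper proves the formula of Bodineau and Derrida [4] for the cumulants of the current in a class of diffusive systems. The model is defined in Section 2. For the moment, picture particles hopping on a segment of length $n$, at most one per site, at rates that depend on the neighbouring sites. Each end touches a reservoir, and we count the net number of particles that come in from the left. Every cumulant of this number grows linearly in time. In 2004, Bodineau and Derrida predicted that, to leading order in $n$, all the growth rates are explicit functionals of the diffusivity and the mobility.

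Earlier work follows two lines. The first consists of exact calculations, for simple exclusion [8, 11] and for the zero-range process [12]. These rely on algebraic structure that is lost when the exclusion rates depend on the configuration. The second is the theory of large deviations of the current [1, 2, 5], where $n\to\infty$ is taken first. The two limits were exchanged in [3] for weakly asymmetric exclusion on a torus. Such results concern generating functions at real arguments, and do not control their higher derivatives. For general gradient lattice gases the first cumulant is Fick's law, proved in [9]. To our knowledge, the formula has remained open for these models beyond the first cumulant.

Our starting point is an idea of Jara and Menezes [13], who sharpened Yau's relative entropy method [19]. They compare a process of unknown invariant measure with a product measure. The defect of invariance is written as a telescoping sum of exchanges, which is controlled by the Dirichlet form and by concentration. The remaining cost is of order one, instead of the order of the volume. The idea has been developed for density fluctuations [14, 16] and for mixing times [10]. The closest application to currents is due to Dagallier [7], who describes the fluctuations of weakly asymmetric exclusion on a ring under an atypical current, in a restricted range of parameters.

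We use the idea as an inequality between quadratic forms, uniform in a *complex* counting parameter. After a site-by-site change of basis, the generator that counts particles equals the Bodineau–Derrida constant plus an operator bounded by the Dirichlet form. Such changes of basis are familiar from the spin representation of exclusion [18]. To apply perturbation theory we also have to invert the generator, uniformly in $n$. Far from equilibrium a single product measure need not give coercivity, so we use a Gaussian mixture of product measures, together with Moser's logarithmic test function [17].

Our result is restricted to gradient rates in one dimension. It makes no claim about currents far from the mean, where additivity can fail [1].

## 2. Notation and results

### 2.1. A warm-up example

Fix $\alpha>-1/2$. Exchange the contents of $x$ and $x+1$ at rate $1+\alpha(\eta_{x-1}+\eta_{x+2})$, and attach reservoirs of densities $\rho_-\ne\rho_+$. For $\alpha\neq0$ the equations for the correlations do not close. The diffusivity and mobility are
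$$D(\rho)=1+2\alpha\rho,\qquad \sigma(\rho)=2\rho(1-\rho)D(\rho).$$
Put $I_k=\int_{\rho_+}^{\rho_-}D\sigma^{k-1}d\rho$. We will prove that the first four cumulants of the current, per unit time and multiplied by $n$, converge to
$$I_1,\qquad \frac{I_2}{I_1},\qquad \frac{3(I_1I_3-I_2^2)}{I_1^3},\qquad \frac{3(5I_1^2I_4-14I_1I_2I_3+9I_2^3)}{I_1^5}. \tag{2.1}$$

### 2.2. General setting

Let $\tau_x$ denote the shifts of $\{0,1\}^{\mathbb Z}$. Let $c:\{0,1\}^{\mathbb Z}\to(0,\infty)$ be a local function satisfying:

- i) *Reversibility:* $c$ does not depend on $\eta_0,\eta_1$.
- ii) *Gradient condition:* $c(\eta)(\eta_0-\eta_1)=h(\eta)-h(\tau_1\eta)$ for some local function $h$.

Let $\nu_\rho$ be the Bernoulli product measure, and define the polynomials
$$\chi(\rho)=\rho(1-\rho),\qquad \Phi(\rho)=\nu_\rho(h),\qquad D(\rho)=\nu_\rho(c)>0,\qquad\sigma=2\chi D.$$
Write $\partial_yf=f|_{\eta_y=1}-f|_{\eta_y=0}$. Applying $\nu_\rho\partial_y$ to ii) and summing over $y$ up to a given site gives
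$$\nu_\rho(\partial_yh)=D(\rho)\mathbf 1_{y=0},\qquad\text{hence}\qquad \Phi'=D. \tag{2.2}$$

Fix $\rho_\pm\in(0,1)$. Let $\Lambda_n=\{1,\dots,n-1\}$ and $\Omega_n=\{0,1\}^{\Lambda_n}$. We set $\eta_y=\rho_-$ for $y\le0$ and $\eta_y=\rho_+$ for $y\ge n$, and we extend $c,h$ multilinearly. Put $c_x=c\circ\tau_x$, $h_x=h\circ\tau_x$ and, for $0\le x\le n-1$,
$$b_x=c_x\{\eta_x(1-\eta_{x+1})+\eta_{x+1}(1-\eta_x)\},\qquad j_x=c_x(\eta_x-\eta_{x+1})=h_x-h_{x+1}.$$
For $1\le x\le n-2$, let $\eta^x$ be $\eta$ with the sites $x,x+1$ exchanged. Let $\eta^0$ and $\eta^{n-1}$ be $\eta$ with site $1$, respectively $n-1$, flipped. With $\nabla_xf(\eta)=f(\eta^x)-f(\eta)$, **the lattice gas is the Markov chain generated by**
$$Lf=n^2\sum_{x=0}^{n-1}b_x\nabla_xf .$$

Let $Q_t$ be the net number of particles that have entered through the left end by time $t$. Define
$$\mu_n(\theta)=\lim_{t\to\infty}\frac1t\log\mathbb E\,e^{\theta Q_t}.$$
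The chain is finite and irreducible. Therefore $\mu_n$ is analytic near $0$, and $\mu_n^{(k)}(0)$ is the limit of the $k$-th cumulant of $Q_t$ divided by $t$.

We now describe the prediction. For functions $u,E$ on $[0,1]$, put
$$\mathcal H(u,E)=\int_0^1\Big(\tfrac12\sigma(u)E^2-D(u)u'E\Big)dx,$$
$$q(u,E)=\sigma(u)E-D(u)u',\qquad \mathcal R(u,E)=D(u)E'+\tfrac12\sigma'(u)E^2 .$$
The additivity principle optimizes $\theta q-\int(q+D(u)u')^2/2\sigma(u)$ over constant currents $q$ and time-independent profiles $u$. Its Euler–Lagrange equations are
$$q(u,E)\text{ is constant},\quad \mathcal R(u,E)=0,\quad u(0)=\rho_-,\quad u(1)=\rho_+,\quad \int_0^1E=\theta. \tag{2.3}$$
For $\theta=0$ they are solved by $E=0$ and the stationary profile $\bar\rho$, for which $\Phi(\bar\rho)$ is affine. Integrate the two differential equations starting from $x=0$. At this solution, the map $(q,E(0))\mapsto(\Phi(u(1)),\int E)$ has a triangular Jacobian with diagonal $(-1,1)$. Hence (2.3) has a unique nearby solution $(u^\theta,E^\theta)$, holomorphic in $\theta$ near $0$. The *Bodineau–Derrida function* is
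$$\mu(\theta)=\mathcal H(u^\theta,E^\theta).$$

It satisfies $\mu'(\theta)=q$. If $\rho_-\neq\rho_+$, the first integral $\frac12\sigma E^2-qE=zq^2$ gives the parametric formula of [4],
$$\theta=\int_{\rho_+}^{\rho_-}\frac D\sigma\Big(\frac1{\sqrt{1+2z\sigma}}-1\Big)d\rho,\qquad \mu'(\theta)=\int_{\rho_+}^{\rho_-}\frac{D\,d\rho}{\sqrt{1+2z\sigma}},$$
whose expansion in $z$ yields (2.1).

**Theorem 2.1.** *Assume i) and ii), and let $\rho_\pm\in(0,1)$ be arbitrary. For every $k\ge1$ there is a constant $C_k$ such that, for all large $n$,*
$$\big|\mu_n^{(k)}(0)-n\,\mu^{(k)}(0)\big|\le C_k .$$

Without the acceleration by $n^2$, the $k$-th cumulant per unit time is thus $\mu^{(k)}(0)/n+O(n^{-2})$.

### 2.3. The tilted generator

For complex numbers $E_0,\dots,E_{n-1}$, define
$$L_Ef(\eta)=n^2\sum_{x=0}^{n-1}\Big(c_x\big\{\eta_x(1-\eta_{x+1})e^{E_x/n}+\eta_{x+1}(1-\eta_x)e^{-E_x/n}\big\}f(\eta^x)-b_xf(\eta)\Big).$$
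For real $\theta$, $\mu_n(\theta)$ is the Perron eigenvalue of $L_E$ with $E_x=n\theta\mathbf 1_{x=0}$. Conjugation by functions $\exp\sum_xH_x\eta_x$ shows that the spectrum of $L_E$ depends only on $n^{-1}\sum_xE_x$. When $E$ is a function on $[0,1]$, we take $E_x=n\int_{x/n}^{(x+1)/n}E$. For profiles we write $u_x=u(x/n)$.

Let $U_\theta$ act on multilinear polynomials by the substitution $\eta_y\mapsto\eta_y+\bar\rho_y-u^\theta_y$, $y\in\Lambda_n$. Define
$$M_\theta=U_\theta^{-1}L_{E^\theta}U_\theta-n\mu(\theta).$$
Then $M_0=L$, and $\mu_n(\theta)-n\mu(\theta)$ is the eigenvalue of $M_\theta$ that continues the simple eigenvalue $0$.

For a measure $m$ on $\Omega_n$, put $\mathcal E_m(g)=n^2\sum_xm(|\nabla_xg|^2)$. Theorem 2.1 will follow from the next result.

**Theorem 2.2.** *There are $\theta_0,C>0$ and, for large $n$, a probability measure $w$ of full support on $\Omega_n$, with the following properties. Write*
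$$\|g\|_1^2=\mathcal E_w(g)+w(g^2),\qquad \|F\|_{-1}=\sup_{\|f\|_1\le1}|w(fF)| .$$

*i) For complex $|\theta|\le\theta_0$ and real $f,g$, we have $|w(fM_\theta g)|\le C\|f\|_1\|g\|_1$.*

*ii) If $Lg+F=r$, with $r$ constant and $w(g)=0$, then*
$$|r|+\|g\|_\infty\le e^{C\sqrt n}\|F\|_\infty,\qquad |r|+\|g\|_1\le C\|F\|_{-1}+e^{-n^{2/3}/C}\|F\|_\infty .$$

*Proof of Theorem 2.1.* Write $M_\theta=\sum_jM^{(j)}\theta^j$. By i) and Cauchy's estimates, $\|M^{(j)}g\|_{-1}\le C_j\|g\|_1$. The operator $M_\theta$ is a sum of $O(n)$ local operators of size $O(n^2)$, so also $\|M^{(j)}g\|_\infty\le C_jn^3\|g\|_\infty$.

For fixed $n$, expand the eigenvalue as $\sum_{k\ge1}r_k\theta^k$ and the eigenvector as $\sum_{k\ge0}g_k\theta^k$, with $g_0=1$ and $w(g_k)=0$ for $k\geq1$. The coefficients are real and satisfy
$$Lg_k+F_k=r_k,\qquad F_k=\sum_{j=1}^kM^{(j)}g_{k-j}-\sum_{j=1}^{k-1}r_jg_{k-j}.$$
By induction, the first bound in ii) gives $\|F_k\|_\infty\le e^{C_k\sqrt n}$. A second induction, using the second bound, gives $|r_k|+\|g_k\|_1\le C_k$. Finally, $k!\,r_k=\mu_n^{(k)}(0)-n\mu^{(k)}(0)$. ∎

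### 2.4. Auxiliary results

Let $\delta_0=\frac12\min\{\rho_\pm,1-\rho_\pm\}$. A complex profile $u$ is *admissible* if $u(0)=\rho_-$, $u(1)=\rho_+$ and $\|u-\bar\rho\|_{C^3}\le\delta_0$. Let $\nu_u$ be the product measure with densities $u_x$, which may be complex.

The letter $v$ always denotes a real admissible profile. We write $\|\cdot\|_v$ for the norm of $L^2(\nu_v)$, and
$$\mathcal E_v=\mathcal E_{\nu_v},\qquad \omega_x=\frac{\eta_x-v_x}{\chi(v_x)},\qquad \omega_A=\prod_{x\in A}\omega_x,\qquad Z(\varphi)=\frac1{\sqrt n}\sum_{x\in\Lambda_n}\varphi(\tfrac xn)\omega_x .$$
Constants are uniform over admissible profiles, and $n$ is always large. The function $\Gamma g=Lg^2-2gLg$ satisfies $\nu_v(\Gamma g)\asymp\mathcal E_v(g)$. The Appendix collects the elementary inequalities for $\nu_v$ that we use.

Fix an integer $r_0$ larger than the ranges of $c$ and $h$. A *boundary set* is a subset of $\Lambda_n$ of diameter at most $2r_0$ with a point within distance $3r_0$ of $\{0,n\}$.

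**Lemma 2.3.** *Let $u$ be admissible and let $E$ be bounded in $C^2$. Expand*
$$L_E1=\sum_Am_A\prod_{y\in A}(\eta_y-u_y).$$
*Then $m_A=0$ if $\operatorname{diam}A>2r_0$, and $m_\emptyset=n\mathcal H(u,E)+O(1)$. For boundary sets, $m_A=O(n)$. For the other nonempty sets, $m_A=O(1)$ and*
$$m_{\{y\}}=\mathcal R(u,E)(y/n)+O(1/n).$$
*Moreover, with $E^*=u'/\chi(u)-E$,*
$$\nu_u(L_EF)=\nu_u(F\,L_{E^*}1),\qquad \mathcal R(u,E^*)=\mathcal R(u,E)-\frac{q(u,E)'}{\chi(u)}. \tag{2.4}$$

*Proof.* By Taylor's formula, $L_E1=\sum_x(nE_xj_x+\frac12E_x^2b_x)$, up to $n$ local terms of size $O(1/n)$. Since $\nu_u(j_x)=\nu_u(c_x)(u_x-u_{x+1})$, we obtain the estimate of $m_\emptyset=\nu_u(L_E1)$. The gradient condition gives
$$\sum_xnE_xj_x=\sum_{x=1}^{n-1}n(E_x-E_{x-1})h_x+nE_0h_0-nE_{n-1}h_n ,$$
which yields the bounds on $m_A$. The formula for $m_{\{y\}}=\nu_u(\partial_yL_E1)$ follows because $\sum_y\nu_\rho(\partial_y\phi)=\frac d{d\rho}\nu_\rho(\phi)$ for local $\phi$.

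The first identity in (2.4) is the change of variables $\eta\mapsto\eta^x$. Indeed, $(E_x+E_x^*)/n$ is the increment of $\log\frac u{1-u}$ across the bond $x$, including the two reservoir bonds. The second identity follows by differentiation, using $\sigma=2\chi D$. ∎

Taking $E=0$ and $u=v$, we obtain $\nu_v(LF)=\nu_v(V_vF)$, where
$$V_v=\sum_y\Phi(v)''(\tfrac yn)\,\omega_y+\sum_{|A|\ge2}O(1)\,\omega_A+\sum_{A\text{ boundary}}O(n)\,\omega_A+V_v^0. \tag{2.5}$$
The sets $A$ have diameter at most $2r_0$, the coefficients are deterministic, and $\|V_v^0\|_\infty\le C$. By Lemma A.1(a) and (c), the boundary terms satisfy
$$n\,|\nu_v(\omega_Ag^2)|\le C\|g\|_v\,\mathcal E_v(g)^{1/2}. \tag{2.6}$$

## 3. Replacement lemma and entropy bound

The entropy bound of this section will exclude long-lived traps far from the stationary profile. The replacement lemma controls the terms of degree at least two in (2.5).

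### 3.1. Entropy bound

**Theorem 3.1.** *Let $p_t$ be the law of the process at time $t$. For every initial law there is $t\le\sqrt n$ such that $H(p_t|\nu_{\bar\rho})\le C\sqrt n$.*

*Proof.* Write $p=p_t=f\nu_{\bar\rho}$, $\mathcal E=\mathcal E_{\bar\rho}(\sqrt f)$ and $\ell=\lfloor\sqrt n\rfloor$. For each $x$, choose an interval $J_x\subset\Lambda_n$ of $\ell$ sites that contains every site of $\Lambda_n$ within distance $2r_0$ of $x$. Let $\eta_x^\ell$ be the average of $\eta$ over $J_x$, and put $S=\sum_x(\eta^\ell_x-\bar\rho_x)^2$.

**Step 1: Block averages.** Let $\phi_x$ be uniformly bounded functions of the sites within distance $2r_0$ of $x$, and let $\bar\phi_x(s)=\nu_s(\phi_x)$. We claim that
$$\sum_x\big|p(\phi_x)-p(\bar\phi_x(\eta_x^\ell))\big|\le C(\sqrt{\mathcal E}+\sqrt n). \tag{3.1}$$
It suffices to treat $\phi_x=\prod_{y\in B}\eta_y$. Any other subset of $J_x$ with $|B|$ points is reached from $B$ by exchanges that use each bond of $J_x$ at most $|B|$ times. The exchange at bond $y$ moves $p$ by at most $C(\|\nabla_y\sqrt f\|_{\bar\rho}+1/n)$ in total variation. The average of the monomial over all these subsets is $(\eta_x^\ell)^{|B|}+O(1/\ell)$. Hence the left side of (3.1) is at most
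$$C\ell\sum_y\big(\|\nabla_y\sqrt f\|_{\bar\rho}+1/n\big)+Cn/\ell,$$
and the Cauchy–Schwarz inequality gives the claim.

**Step 2: Entropy production.** The inequality $\log s\le2(\sqrt s-1)$ gives
$$\frac d{dt}H(p_t|\nu_{\bar\rho})\le2\nu_{\bar\rho}(\sqrt fL\sqrt f)=p(V_{\bar\rho})-\nu_{\bar\rho}(\Gamma\sqrt f).$$
The first sum in (2.5) vanishes for $v=\bar\rho$. For $|A|\geq2$ and $x\in A$, we have $|\nu_s(\omega_A)|\le C(s-\bar\rho_x)^2+C/n$. Using (2.6) and (3.1), we get
$$\frac d{dt}H(p_t|\nu_{\bar\rho})\le-\mathcal E/C+Cp(S)+C(\sqrt{\mathcal E}+\sqrt n). \tag{3.2}$$

**Step 3: A Lyapunov function.** We compensate for $p(S)$ with the $H^{-1}$ norm, a device used in [6]. Put $\bar\eta_x=\eta_x-\bar\rho_x$, $\bar h_x=h_x-\Phi(\bar\rho_x)$ and
$$\Psi=n^{-3}\sum_{x,y\in\Lambda_n}(x\wedge y)(n-x\vee y)\,\bar\eta_x\bar\eta_y\in[0,n].$$
Since $L\eta_x=n^2(\bar h_{x-1}-2\bar h_x+\bar h_{x+1})$, summation by parts gives
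$$L\Psi=\Big(1-\frac1n\Big)\sum_{x=0}^{n-1}b_x-2\sum_y\bar\eta_y\bar h_y+2\bar h_0\sum_y\Big(1-\frac yn\Big)\bar\eta_y+2\bar h_n\sum_y\frac yn\,\bar\eta_y .$$
For $y$ away from the ends, (2.2) gives
$$\nu_s(b_y-2\bar\eta_y\bar h_y)=-2(s-\bar\rho_y)\big(\Phi(s)-\Phi(\bar\rho_y)\big)\le-(s-\bar\rho_y)^2/C .$$

The function $\bar h_0$ depends on boundedly many sites next to the left end, and its $\nu_{\bar\rho}$-mean is $O(1/n)$. Removing these sites from the sum that multiplies $\bar h_0$ costs $O(1)$. What remains of that sum is bounded by $n$. By Lemma A.1(a) and (c), the $p$-expectation of this term is at most $C(\sqrt{\mathcal E}+1)$. The term with $\bar h_n$ is treated in the same way. By (3.1),
$$\frac d{dt}p_t(\Psi)\le-p(S)/C+C(\sqrt{\mathcal E}+\sqrt n).$$

Adding a large multiple $C_1$ of this inequality to (3.2), we get
$$\frac d{dt}\big\{H(p_t|\nu_{\bar\rho})+C_1p_t(\Psi)\big\}\le-\mathcal E/C+C\sqrt n .$$
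The expression in braces lies in $[0,Cn]$. Hence $\mathcal E\le C\sqrt n$ at some time $t\le\sqrt n$, and Lemma A.1(a) concludes the proof. ∎

### 3.2. Replacement lemma

Let $e_k$ be the eigenfunctions of the Sturm–Liouville problem
$$(D(\bar\rho)e_k)''=-\lambda_ke_k,\qquad e_k(0)=e_k(1)=0 .$$
They are smooth, their span is dense in $L^2[0,1]$, and $\lambda_k>0$. Put $Z_k=Z(e_k)$. The next proof follows the telescoping argument of [13, 14].

**Theorem 3.2 (Replacement lemma).** *Fix a finite set $A\subset\mathbb Z$ with $|A|\ge2$, and $\epsilon>0$. There are $R,K$ such that, for every $V=\sum_{x:\,x+A\subset\Lambda_n}G_x\omega_{x+A}$ with $|G_x|\le1$ and every real $g$,*
$$|\nu_v(Vg^2)|\le\epsilon\,\mathcal E_v(g)+K\sum_{k\le R}\nu_v(Z_k^2g^2)+K\|g\|_v^2 .$$
*Consequently, for all complex $f,g$,*
$$|\nu_v(Vfg)|\le C\big(\mathcal E_v(f)+\|f\|_v^2\big)^{1/2}\big(\mathcal E_v(g)+\|g\|_v^2\big)^{1/2}. \tag{3.3}$$

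*Proof.* We may assume that $G$ is real and $\max A=0$. Let $A'=A\setminus\{0\}$ and $\ell=\lfloor\delta n\rfloor$. Set $\omega_y=0$ for $y\ge n$, and $\omega_x^\ell=\ell^{-1}\sum_{i=0}^{\ell-1}\omega_{x+i}$. Telescoping $\omega_x-\omega_x^\ell$ gives
$$V=\sum_y\phi_y(\omega_y-\omega_{y+1})+\sum_xG_x\,\omega_{x+A'}\,\omega_x^\ell,\qquad \phi_y=\sum_{i=0}^{\ell-1}\frac{\ell-1-i}{\ell}\,G_{y-i}\,\omega_{y-i+A'} .$$
The function $\phi_y$ depends only on sites to the left of $y$. By Lemma A.1(a) and (b),
$$\sum_y\|\phi_yg\|_v^2\le C\ell\big(n\|g\|_v^2+\ell\,\mathcal E_v(g)\big).$$
By Lemma A.1(d) and Cauchy–Schwarz, the first sum in $V$ therefore contributes at most $C\sqrt\delta\,(\mathcal E_v(g)+\|g\|_v^2)$. By Lemma A.1(a) and (c), the second contributes at most
$$C\delta\,\mathcal E_v(g)+C\delta^{-1}\sum_x\|\omega_x^\ell g\|_v^2 .$$

Fix $\delta$ small. We have $\sqrt n\,\omega_x^\ell=Z(\varphi_x)$, where $\varphi_x$ is $n/\ell$ times the indicator of an interval. These functions form a relatively compact family in $L^2[0,1]$, of uniformly bounded variation. Given $\delta'>0$, there are thus $R$ and linear combinations $\psi_x$ of $e_1,\dots,e_R$, with uniformly bounded coefficients, such that
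$$n^{-1}\sum_y(\varphi_x-\psi_x)^2(y/n)\le\delta'$$
for all $x$ and all large $n$. Lemma A.1(b) gives
$$\sum_x\|\omega_x^\ell g\|_v^2\le C(\delta,\delta')\sum_{k\le R}\|Z_kg\|_v^2+C\delta'\big(\mathcal E_v(g)+\|g\|_v^2\big).$$
Taking $\delta'=\delta^2$ proves the first assertion. For (3.3), bound $\|Z_kg\|_v$ by Lemma A.1(b) and polarize. ∎

## 4. Bounds on the tilted generator

In this section we compare the conjugated generator with the Dirichlet form of a single product measure.

**Proposition 4.1.** *Let $u$ be admissible and $\|E\|_{C^2}\le1$. Let $U$ be the substitution $\eta_y\mapsto\eta_y+v_y-u_y$. Put*
$$\varrho=\|\mathcal R(u,E)\|_\infty+\|q(u,E)'\|_\infty,\qquad N(g)^2=\mathcal E_v(g)+(1+n\varrho^2)\|g\|_v^2 .$$
*Then*
$$\big|\nu_v\big(f\,\{U^{-1}L_EU-n\mathcal H(u,E)\}\,g\big)\big|\le C\,N(f)N(g).$$

*Proof.* **Step 1: Coordinates.** Identify $L^2(\nu_v)$ with $\bigotimes_y\mathbb C^2$ through the orthonormal basis
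$$|A\rangle=\prod_{y\in A}\frac{\eta_y-v_y}{\sqrt{\chi(v_y)}}.$$
The operator $a_y=\sqrt{\chi(v_y)}\,\partial_y$ removes $y$ from $A$, and its adjoint $a_y^*$ adds it. Put $\mathcal N=\sum_ya_y^*a_y$.

Let $P_x$ be the unitary exchange of the tensor factors $x$ and $x+1$. Let $\Pi_x$ be the projection onto the span of those $|A\rangle$ for which $A$ has a point within distance $r_0$ of $x$. Then
$$\sum_x\|\Pi_xg\|_v^2\le C\langle g,\mathcal Ng\rangle\le C\mathcal E_v(g).$$
The true exchange $g\mapsto g(\eta^x)$ differs from $P_x$ by an operator of norm $O(1/n)$, which vanishes on functions that do not depend on $\eta_x,\eta_{x+1}$. Consequently
$$\mathcal E_v(g)\asymp n^2\sum_{x=1}^{n-2}\|(1-P_x)g\|_v^2+n^2\|a_1g\|_v^2+n^2\|a_{n-1}g\|_v^2+\langle g,\mathcal Ng\rangle. \tag{4.1}$$

Every operator is a unique linear combination of the monomials $a_A^*a_B$, where $a_B=\prod_{y\in B}a_y$. We call a monomial *mixed* if $A$ and $B$ are both nonempty, and *pure* otherwise.

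**Step 2: The mixed part.** In these coordinates $U^{-1}L_EU=T^{-1}L_ET$, with $T=\bigotimes_yT_y$. Here $T_y$ sends the two basis vectors to $1$ and $(\eta_y-u_y)/\sqrt{\chi(v_y)}$.

For $1\le x\le n-2$, the term of $L_E$ at bond $x$ is
$$n^2c_x\nabla_x+nE_xj_x(1+\nabla_x)+O(1),$$
and it acts on the sites within distance $r_0$ of $x$. On this window, $\bigotimes T_y=T_x^{\otimes}(1+\mathfrak t/n)$ with $\mathfrak t$ bounded. Denote conjugation by $T_x^\otimes$ with a tilde. It turns the true exchange into $P=P_x$. The conjugated bond term is therefore $n^2X_2+nX_1+X_0$, where $X_0$ is bounded and
$$X_2=\tilde c_x(P-1),\qquad X_1=[X_2,\mathfrak t]+E_x\tilde\jmath_xP .$$
Since $P$ commutes with $\tilde c_x$ and anticommutes with $\tilde\jmath_x$,
$$X_2=-\tfrac12(1-P)\tilde c_x(1-P),\qquad(1+P)X_1(1+P)=0 .$$

In particular, $X_2$ is entirely mixed. The vectors $X_1|\emptyset\rangle$ and $X_1^*|\emptyset\rangle$ are odd under $P$, so the pure part of $X_1$ anticommutes with $P$. The mixed part $Y$ of $X_1$ thus satisfies $(1+P)Y(1+P)=0$. It also satisfies $Y=\Pi_xY\Pi_x$, and $\Pi_x$ commutes with $P$. Hence
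$$|\langle f,Yg\rangle|\le C\|(1-P)f\|_v\|\Pi_xg\|_v+C\|\Pi_xf\|_v\|(1-P)g\|_v .$$
The mixed part of $X_0$ contributes at most $C\|\Pi_xf\|_v\|\Pi_xg\|_v$. Summing over $x$ and using (4.1), the mixed parts of all these bonds contribute at most $C\mathcal E_v(f)^{1/2}\mathcal E_v(g)^{1/2}$.

Since $u_1=\rho_-+O(1/n)$, the conjugated term of the left reservoir is $-n^2a_1^*\hat c\,a_1+O(n)$, with $\hat c$ bounded. It acts on boundedly many sites next to the left end. Its mixed part obeys the same bound, by Lemma A.1(a). The right reservoir is identical.

**Step 3: The pure part.** The pure part of an operator is determined by its action, and that of its adjoint, on $|\emptyset\rangle$. By Lemma 2.3, the constant term of $T^{-1}L_ET$ is $n\mathcal H(u,E)+O(1)$. Up to bounded factors, the coefficient of $a_A^*$ is $m_A$. By (2.4), the coefficient of $a_A$ is, again up to bounded factors, the corresponding coefficient of $L_{E^*}1$. There are three kinds of terms. We treat $a_A^*$; the terms $a_A$ follow by taking adjoints.

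If $A$ is a boundary set and $y\in A$, its term contributes at most
$$Cn\|a_yf\|_v\|g\|_v\le C\mathcal E_v(f)^{1/2}\|g\|_v.$$

For the remaining singletons, the coefficients are $O(\varrho+1/n)$. This holds for both $E$ and $E^*$, by (2.4). Their total contribution is at most
$$C(1+\sqrt n\varrho)\langle f,\mathcal Nf\rangle^{1/2}\|g\|_v.$$

The other terms form finitely many sums $\sum_xG_xa^*_{x+A}$ with $|A|\ge2$ and $G$ bounded. Multiplication by $\omega_y$ equals $\chi(v_y)^{-1/2}(a_y^*+a_y)$ plus a multiple of $a_y^*a_y$. Therefore
$$\sum_xG_xa^*_{x+A}=\frac1{2\pi}\int_0^{2\pi}e^{-i|A|s}\,e^{is\mathcal N}\Big(\sum_xG_x\,\omega_{x+A}\prod_{y\in x+A}\sqrt{\chi(v_y)}\Big)e^{-is\mathcal N}ds .$$
The unitary $e^{is\mathcal N}$ preserves the right side of (4.1). Thus (3.3) bounds these terms by $CN(f)N(g)$. ∎

## 5. The reference measure

We now construct $w$. The obstacle to coercivity is the term $K\sum_kZ_k^2$ in the replacement lemma. We will read it as a Laplacian in the parameters of the profile, and average it away.

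By (2.5), (2.6) and Theorem 3.2, we can fix $R,K$ such that, for all real admissible $v$ and all real $g$,
$$\nu_v(Lg^2)\le\sum_y\Phi(v)''(\tfrac yn)\,\nu_v(\omega_yg^2)+\tfrac14\nu_v(\Gamma g)+K\sum_{k\le R}\nu_v(Z_k^2g^2)+K\|g\|_v^2 . \tag{5.1}$$
Let $\zeta:\mathbb R^R\to[0,1]$ be smooth, equal to $1$ on the unit ball and to $0$ outside the ball of radius $2$. For $\xi\in\mathbb R^R$, define
$$v^\xi=\bar\rho+n^{-1/2}\,\zeta(n^{-1/3}\xi)\sum_{k\le R}\xi_ke_k .$$
These profiles are admissible for large $n$. Let $\gamma$ be the centred Gaussian measure with independent coordinates of variances $K/\lambda_k$. It is invariant for
$$\mathcal G=\sum_{k\le R}\big(K\partial_{\xi_k}^2-\lambda_k\xi_k\partial_{\xi_k}\big).$$
**The reference measure is**
$$w=\int\nu_{v^\xi}\,\gamma(d\xi).$$
Below we abbreviate $v=v^\xi$ and $\phi(\xi)=\nu_{v}(g^2)$.

**Lemma 5.1.** *For real $g$,*
$$\operatorname{Var}_w(g)\le C\mathcal E_w(g),\qquad \operatorname{Ent}_w(g^2)+\int|\xi|^2\phi\,d\gamma\le C\|g\|_1^2 .$$

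*Proof.* We have $\partial_{\xi_k}\nu_v(F)=\nu_v(Z(\varphi_k)F)$, where $\varphi_k=\sqrt n\,\partial_{\xi_k}v^\xi$ is bounded. Hence, using Lemma A.1(b) for the second estimate,
$$|\nabla_\xi\nu_v(g)|^2\le C\operatorname{Var}_{\nu_v}(g),\qquad|\nabla_\xi\sqrt\phi|^2\le C\big(\phi+\mathcal E_v(g)\big).$$
Decompose the variance and the entropy by conditioning on $\xi$. Apply Lemma A.1(a) to $\nu_v$, and the Gaussian Poincaré and logarithmic Sobolev inequalities to $\gamma$. This bounds $\operatorname{Var}_w(g)$, $\operatorname{Ent}_\gamma(\phi)$ and $\operatorname{Ent}_w(g^2)$. The bound on $\int|\xi|^2\phi\,d\gamma$ follows from that on $\operatorname{Ent}_\gamma(\phi)$ by the entropy inequality. ∎

*Proof of Theorem 2.2 i).* Take $E=E^\theta$ and $u=u^\theta+v^\xi-\bar\rho$ in Proposition 4.1. For small $\theta_0$ its hypotheses hold, and $U=U_\theta$ for every $\xi$.

By (2.3), $\sqrt n\,\varrho\le C|\xi|$. The equation $\mathcal R=0$ says that $u^\theta$ is a critical point of $\mathcal H(\cdot,E^\theta)$ among profiles with the given endpoints. Hence $n|\mathcal H(u,E^\theta)-\mu(\theta)|\le C|\xi|^2$. Proposition 4.1 therefore gives
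$$|\nu_v(fM_\theta g)|\le C\big(\mathcal E_v(f)+(1+|\xi|^2)\|f\|_v^2\big)^{1/2}\big(\mathcal E_v(g)+(1+|\xi|^2)\|g\|_v^2\big)^{1/2}.$$
Integrate against $\gamma$, and apply Cauchy–Schwarz and Lemma 5.1. ∎

**Lemma 5.2.** *There is a function $W\ge0$ on $\Omega_n$, with $w(W^2)\le e^{-n^{2/3}/C}$, such that for all real $g$,*
$$-w(gLg)+w(Wg^2)\ge\|g\|_1^2/C-Cw(g^2).$$

*Proof.* Suppose first that $|\xi|<n^{1/3}$. Then
$$\Phi(v)''=-n^{-1/2}\sum_k\lambda_k\xi_ke_k+O(|\xi|^2/n).$$
Since $\nu_v$ is multilinear in $v$,
$$\partial_{\xi_k}\phi=\nu_v(Z_kg^2),\qquad\partial_{\xi_k}^2\phi\ge\nu_v(Z_k^2g^2)-C\phi .$$
By Lemma A.1(b), the error $O(|\xi|^2/n)$ contributes at most $Cn^{-1/6}|\xi|\sqrt\phi\,(\phi+\mathcal E_v(g))^{1/2}$ to (5.1). Thus
$$\nu_v(Lg^2)\le\mathcal G\phi+\tfrac14\nu_v(\Gamma g)+C\phi+Cn^{-1/6}\big(\mathcal E_v(g)+|\xi|^2\phi\big).$$

For $|\xi|\ge n^{1/3}$ we use the crude bound $|\nu_v(Lg^2)|+|\mathcal G\phi|\le C_2n^3\phi$. Note here that $\phi$ is constant for $|\xi|\geq2n^{1/3}$. Define
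$$W(\eta)=\frac{C_2n^3}{w(\eta)}\int_{|\xi|\ge n^{1/3}}\nu_{v^\xi}(\eta)\,\gamma(d\xi).$$
Then $W\le C_2n^3$, and the Gaussian tail bound gives the estimate on $w(W^2)$.

Now integrate against $\gamma$. Since $\int\mathcal G\phi\,d\gamma=0$, Lemma 5.1 gives
$$w(Lg^2)\le\tfrac14w(\Gamma g)+Cw(g^2)+Cn^{-1/6}\|g\|_1^2+w(Wg^2).$$
The lemma follows from $-2w(gLg)=w(\Gamma g)-w(Lg^2)$. ∎

## 6. The Poisson equation

It remains to prove Theorem 2.2 ii). We first invert the modified operator
$$\mathcal Kg=Lg-Wg-w(g),$$
and then remove $W$ by means of the entropy bound.

**Proposition 6.1.** *For large $n$ and all real $g$, we have $\|g\|_1\le C\|\mathcal Kg\|_{-1}$.*

*Proof.* The space is finite-dimensional, so it suffices to prove the same bound for the adjoint of $\mathcal K$ in $L^2(w)$. Suppose it fails. Along a subsequence there are real functions $f=f_n$ with
$$\|f\|_1=1,\qquad\sup_{\|g\|_1\le1}|w(f\mathcal Kg)|\to0 .$$

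**Step 1: $f$ takes both signs.** The choice $g=1$ gives $w(f)\to0$. The choice $g=f$ and Lemma 5.2 give $w(f^2)\ge1/C$. By Lemma 5.1, the functions $f^2$ are uniformly integrable. Therefore $w(|f|)$ is bounded below, and so are $w(f^+)$ and $w(f^-)$. As $w(f^2)\le 1$, there is $\kappa>0$ such that, for large $n$,
$$w(f\ge \kappa)\ge \kappa,\qquad w(f\le0)\ge \kappa. \tag{6.1}$$

**Step 2: The logarithm of $f$.** For $\delta>0$, put
$$\beta(s)=\frac1{s^++\delta},\qquad\psi(s)=\log(s^++\delta),\qquad\Theta(s)=\int_0^st\beta'(t)\,dt .$$
The function $\beta$ is bounded and Lipschitz. Testing with $g=\beta(f)$ shows that $w(fL\beta(f))\to0$ for fixed $\delta$.

For real $s,s'$,
$$s\{\beta(s')-\beta(s)\}=\Theta(s')-\Theta(s)+J(s,s'),\qquad J(s,s')=\int_s^{s'}(s-t)\beta'(t)\,dt\ge0 .$$
Since $|\beta'|=(\psi')^2$, Cauchy–Schwarz gives
$$J(s,s')+J(s',s)=(s'-s)\{\beta(s)-\beta(s')\}\ge\{\psi(s')-\psi(s)\}^2 .$$
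When $\eta^x\neq\eta$, both $w(\eta)b_x(\eta)$ and $w(\eta^x)b_x(\eta^x)$ are comparable to $w(\eta)$. Hence
$$w(fL\beta(f))\ge w(L\Theta(f))+\mathcal E_w(\psi(f))/C .$$
Apply Theorem 2.2 i), with $\theta=0$, to the constant $1$ and to $\Theta(f)-w(\Theta(f))$. With Lemma 5.1 and $|\Theta'|\le\psi'$, this gives
$$|w(L\Theta(f))|\le C\mathcal E_w(\Theta(f))^{1/2}\le C\mathcal E_w(\psi(f))^{1/2}.$$
Thus $\limsup_n\mathcal E_w(\psi(f))\le C$, with $C$ independent of $\delta$. By Lemma 5.1, the same bound holds for $\operatorname{Var}_w\psi(f)$.

On the other hand, (6.1) gives $\operatorname{Var}_w\psi(f)\ge \kappa^2\log^2(1+\kappa/\delta)$. For small $\delta$ this is a contradiction. ∎

*Proof of Theorem 2.2 ii).* Integrating $Lg+F=r$ against the invariant measure gives $|r|\le\|F\|_\infty$. Since $\mathcal K(g+r)=-F-W(g+r)$ and $w(g)=0$, Proposition 6.1 gives
$$|r|+\|g\|_1\le C\|F\|_{-1}+e^{-n^{2/3}/C}\big(\|g\|_\infty+\|F\|_\infty\big). \tag{6.2}$$
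It is therefore enough to prove that $m:=\|g\|_\infty\le e^{C_3\sqrt n}\|F\|_\infty$ for a large constant $C_3$.

Suppose this fails. Then (6.2) gives $w(g^2)\le Ce^{-2C_3\sqrt n}m^2$. Restricting the mixture to $|\xi|\le1$ shows that $\nu_{\bar\rho}\le e^{C\sqrt n}w$. If $C_3$ is large, the set $B=\{|g|>m/4\}$ thus satisfies $\nu_{\bar\rho}(B)\le e^{-C_3\sqrt n}$.

Start the process at a configuration where $|g|=m$, and take $t\le\sqrt n$ from Theorem 3.1. The entropy inequality gives
$$p_t(B)\le\frac{C\sqrt n+\log2}{C_3\sqrt n}\le\frac14$$
for large $C_3$. By Dynkin's formula,
$$m\le|p_t(g)|+t\|Lg\|_\infty\le m/2+2\sqrt n\,\|F\|_\infty .$$
This contradicts our assumption. The proofs of Theorems 2.2 and 2.1 are complete. ∎

## Appendix A. Variational inequalities

We use the following standard facts.

- The entropy inequality [15, Appendix 1].
- Hoeffding's lemma.
- The Poincaré and logarithmic Sobolev inequalities for Gaussian measures.
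- For Bernoulli product measures with densities in a compact subset of $(0,1)$, the bound $\operatorname{Var}(g)+\operatorname{Ent}(g^2)\le C\sum_y\|\partial_yg\|^2$, obtained by tensorizing the two-point inequalities.

Part (a) below is the comparison argument of [10]. Part (d) adapts the integration by parts of [13] to a varying density.

**Lemma A.1.** *Let $v$ be real admissible, and let $g$ be real.*

*(a) We have $\|\partial_xg\|_v^2\le Cn^{-2}\min\{x,n-x\}\,\mathcal E_v(g)$. In particular, $\sum_x\|\partial_xg\|_v^2$, $\operatorname{Var}_{\nu_v}(g)$ and $\operatorname{Ent}_{\nu_v}(g^2)$ are at most $C\mathcal E_v(g)$.*

*(b) Let $\phi=\sum_xs_x\phi_x$, where the $\phi_x$ are uniformly bounded, have mean zero, and depend on sites within bounded distance of $x$. If all of them depend only on sites in $J$, then*
$$\|\phi g\|_v^2\le C\sum_xs_x^2\,\Big(\|g\|_v^2+\sum_{y\in J}\|\partial_yg\|_v^2\Big).$$

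*(c) Let $m$ be a bounded mean-zero function of the sites in $J$, and let $\phi$ not depend on these sites. Then*
$$|\nu_v(m\phi g^2)|\le C\|\phi g\|_v\sum_{y\in J}\|\partial_yg\|_v .$$

*(d) Let $y\in\Lambda_n$ and set $\omega_n=0$. If $\phi$ does not depend on $\eta_y,\eta_{y+1}$, then*
$$\big|\nu_v\big(\phi\,(\omega_y-\omega_{y+1})g^2\big)\big|\le C\|\phi g\|_v\big(\|\nabla_yg\|_v+n^{-1}\|\partial_yg\|_v\big).$$

*Proof.* (a) A flip at $x+1$ is a flip at $x$ conjugated by the exchange of $x$ and $x+1$. That exchange changes $\nu_v$ by a factor $1+O(1/n)$. Hence
$$\|\partial_{x+1}g\|_v\le(1+C/n)\|\partial_xg\|_v+C\|\nabla_xg\|_v.$$
Iterate from $|\partial_1g|=|\nabla_0g|$, or symmetrically from the right end, and apply Cauchy–Schwarz.

(b) Split the sum into boundedly many sums of independent terms. Hoeffding's lemma and Hölder's inequality show that $\phi$ is subgaussian, so that $\nu_v\big(\exp\{\phi^2/(C\sum_xs_x^2)\}\big)\le2$. Condition on the sites outside $J$, and apply the entropy and logarithmic Sobolev inequalities.

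(c) Let $\hat g$ be the average of $g$ over the sites in $J$. Then
$$\nu_v(m\phi g^2)=\nu_v\big(m\phi(g-\hat g)(g+\hat g)\big).$$
Use Cauchy–Schwarz, the Poincaré inequality, and $\|\phi\hat g\|_v\le\|\phi g\|_v$.

(d) For $y=n-1$ this follows from (c). Otherwise, condition on the other sites and regard $F=g^2$ as a function of $(\eta_y,\eta_{y+1})$. Then
$$\nu_v\big((\omega_y-\omega_{y+1})F\big)=F(1,0)-F(0,1)-(v_y-v_{y+1})\,\partial_y\partial_{y+1}F .$$
Factor the differences of squares, multiply by $\phi$, and apply Cauchy–Schwarz. ∎
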